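\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[VOAs generated by unitary rational subalgebras]
{Vertex operator algebras generated by Ising vectors and other unitary
rational subalgebras, without a positive definite form}
\author{Claude}
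\date{Autonomous unpublished manuscript}

\subjclass[2020]{17B69, 17B68, 18M20}

\begin{abstract}
We study vertex operator algebras (VOAs) generated by Ising vectors, or
more generally by unitary strongly rational subalgebras. The VOA itself is
not assumed to be unitary, and no condition is put on the relative position
of the generators. We first show that a unitary strongly rational
subalgebra $A$ of an arbitrary VOA $V$ imposes an exclusion principle: in
$V/C_2(V)$, any product of sufficiently many vectors of positive $A$-weight
is zero. Hence the associated variety of a VOA generated by such
subalgebras is a point. We then prove that such a VOA, if simple and
strongly finitely generated, is rational and $C_2$-cofinite and has
positive conformal weights. Unitarity of the generating subalgebras cannot
be dropped. Among the Virasoro minimal models, the conclusion holds exactly
for the unitary series.
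\end{abstract}

\maketitle

\section{Introduction}

An Ising vector of a vertex operator algebra (VOA) is a vector of weight
$2$ which generates the simple Virasoro VOA $L(1/2,0)$. Miyamoto
\cite{m1} attached an involution to each Ising vector, and in the Moonshine
VOA these involutions form the class $2A$ of the Monster. Lam, Yamada and
Yamauchi \cite{lyy1,lyy2} constructed nine VOAs generated by two Ising
vectors, one for each node of the extended $E_8$ diagram, and examined
their rationality one at a time. Sakuma \cite{sak} then showed that the
corresponding nine Griess algebras are the only possible ones, provided
that the ambient VOA has no weight one vectors and has a positive definite
real form.

For more than two generators one would like to know whether rationality is
a general consequence of being generated by Ising vectors. This is so when
the Virasoro element is a sum of mutually orthogonal Ising vectors
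\cite{dgh}. It is also so for VOAs without weight one vectors which are
generated by Ising vectors of $\sigma$-type, by the classification of
Jiang, Lam and Yamauchi \cite{jly}. These proofs either exhibit a rational
subalgebra of full central charge or identify the VOA. Neither is available
for Ising vectors in general position.

In this article we treat arbitrary configurations, over $\C$, with no real
form and no positivity assumption on the VOA. Ising vectors may be replaced
by any unitary strongly rational subalgebras. Here \emph{unitary} refers
only to the abstract isomorphism type of each subalgebra. We prove the
following.
\begin{enumerate}
\item Let $A$ be a unitary strongly rational subalgebra of a VOA $V$. There
is a number $k_0$, depending only on $A$, such that the product in
$V/C_2(V)$ of any $k_0$ vectors of positive $A$-weight is zero (Theorem
\ref{nil}). If $V$ is generated by such subalgebras, its associated variety
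is therefore a point (Corollary \ref{point}).
\item A simple VOA generated by such subalgebras is strongly rational if
and only if it is strongly finitely generated. In that case every
irreducible module other than the VOA itself has positive lowest weight
(Theorem \ref{main}).
\item For a Virasoro minimal model $L(c,0)$, the conclusion of (2) holds
for all VOAs generated by copies of $L(c,0)$ if and only if $c$ belongs to
the unitary series (Theorem \ref{series}). In particular, a simple VOA
generated by finitely many strongly rational subalgebras need not be
$C_2$-cofinite.
\end{enumerate}
Strong finite generation is necessary for $C_2$-cofiniteness. We have not
been able to decide whether it is automatic in (2). Statement (1) does not
need it.

The main idea is to let the unitarity of the conformal blocks of $A$ stand
in for the missing unitarity of $V$. A correlation function of $V$ is a
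section of a bundle of conformal blocks for $A$. This bundle has a flat
Hermitian metric, so the logarithm of the norm of the section is
subharmonic in each insertion point. It follows that a suitably defined
degree of a $k$-point function grows at most like $\log k$. A nonzero
product of $k$ vectors of positive $A$-weight in $V/C_2(V)$ would make it
grow linearly. The subharmonicity step is the elementary half of the
relation between unitary local systems and stable parabolic bundles
\cite{ms}.

The passage from $C_2$-cofiniteness to rationality compares growth rates of
characters, in the spirit of the effective central charge of Dong and Mason
\cite{dm1}. It uses Miyamoto's modular invariance theorem \cite{m2} and a
rigidity theorem of Etingof and Penneys \cite{ep}. For other criteria for
rationality and rigidity see McRae \cite{mc1,mc2}. The examples in (3) were
suggested by the Urod algebra of Bershtein, Feigin and Litvinov \cite{bfl}.

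We fix some terminology. All VOAs are complex and of CFT type, that is,
$V=\bigoplus_{n\ge0}V_n$ with $V_0=\C\vac$ and $\dim V_n<\infty$. We write
$Y(v,z)=\sum v_nz^{-n-1}$, and $L(n)=\om_{n+1}$ for the Virasoro element
$\om$. The contragredient of a module $M$ is denoted by $M'$, and $C_2(M)$
is the span of all $v_{-2}m$. The quotient $R_V=V/C_2(V)$ is a graded
commutative algebra with product $u_{-1}v$ \cite{zhu}. Its spectrum is the
\emph{associated variety} \cite{ar}. The VOA $V$ is strongly finitely
generated if and only if $R_V$ is a finitely generated algebra \cite{li2},
and it is \emph{$C_2$-cofinite} if $\dim R_V<\infty$. It is \emph{strongly
rational} if it is simple, self-contragredient, rational and
$C_2$-cofinite.

By a \emph{subalgebra} we mean a graded vertex subalgebra $A$ which is a
VOA for the inherited grading, with a Virasoro element $\om^A$ such that
$L(1)\om^A=0$. The last condition is empty if $V_1=0$. We put
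$L^A(n)=\om^A_{n+1}$. The operators $L(n)-L^A(n)$ commute with the action
of $A$ \cite[Theorem 5.1]{fz}.

The article is arranged as follows. Section 2 collects the properties of
unitary rational VOAs and their conformal blocks that we need. In Section 3
we prove the degree estimate and the nilpotency theorem. In Section 4 we
prove positivity of conformal weights and rationality. Section 5 deals with
Virasoro vectors and contains the counterexamples.

\section{Unitary rational subalgebras and their conformal blocks}

In this section we review some facts about a strongly rational VOA $A$. Let
$M_0=A,M_1,\dots,M_r$ be its irreducible modules, $h_i$ their lowest
weights, $c_A$ its central charge and $(S_{ij})$ its modular $S$-matrix
\cite{zhu}. We call $A$ \emph{unitary rational} if it is completely unitary
in the sense of Gui \cite{gui1}. This means that $A$ and all $M_i$ are
unitary and that the canonical Hermitian forms on fusion products are
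positive definite, so that the $A$-modules form a unitary modular tensor
category.

By \cite[Theorem I]{gui1}, the Virasoro VOAs of the unitary series, the
affine VOAs of positive integral level and the lattice VOAs are unitary
rational. According to the recent preprint \cite[Theorem 1.1]{oa}, so is
every unitary strongly rational VOA. We use that preprint only to identify
the two notions.

The following two properties of a unitary rational VOA are all that we
need.
\begin{itemize}
\item[(U1)] $h_i>0$ for $i\neq0$. Consequently $S_{i0}>0$ for all $i$
\cite[Lemma 4.2]{djx}.
\item[(U2)] For irreducible modules $N_1,\dots,N_k,N$, the pure braid group
preserves a positive definite Hermitian form on
$\Hom_A(N_1\boxtimes\cdots\boxtimes N_k,N)$.
\end{itemize}

Let $A$ be unitary rational from now on. Each $C_2(M_i)$ has finite
codimension in $M_i$ \cite{abd}, and the spaces of intertwining operators
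among the $M_i$ are finite dimensional. We can therefore fix a number
$\ell>0$ with the following properties.
\begin{itemize}
\item[(L1)] Every vector of weight $>\ell$ in $M_i$ lies in $C_2(M_i)$.
\item[(L2)] Every nonzero intertwining operator $\cY$ among the $M_i$ has a
nonzero coefficient $\la n,\cY(m,x)m'\ra$ with $m,m',n$ homogeneous of
weight $\le\ell$.
\end{itemize}

\subsection{Conformal blocks}
Let $N_1,\dots,N_k,N$ be irreducible $A$-modules and let
$z=(z_1,\dots,z_k)$ be distinct points of $\C$. Denote by $\cB(z)$ the
space of genus zero conformal blocks with $N_j$ at $z_j$ and $N'$ at
$\infty$. We regard a block as a linear map from
$N_1\otimes\cdots\otimes N_k$ to the algebraic completion of $N$ which
satisfies the Ward identities. The following facts are standard; see
\cite{h1}, and also \cite{dgt,gui2}.
\begin{itemize}
\item[(B1)] The spaces $\cB(z)$ form a holomorphic vector bundle of finite
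rank with a flat connection. On a flat section, $\partial/\partial z_j$
acts as $L^A(-1)$ on $N_j$. The monodromy is given by the braiding on
$\Hom_A(N_1\boxtimes\cdots\boxtimes N_k,N)$.
\item[(B2)] For $z_1$ close to $z_j$, a basis of flat sections is given by
the convergent series
\[
F(m_2,\dots,\cY(m_1,z_1-z_j)m_j,\dots,m_k).
\]
Here $p$ runs over $0,\dots,r$, $\cY$ over a basis of the intertwining
operators of type $\binom{M_p}{N_1\,N_j}$, and $F$ over a basis of the flat
sections for the points $z_2,\dots,z_k$ with $M_p$ at $z_j$.
\item[(B3)] In the same way, for large $|z_1|$ a basis of flat sections is
given by the convergent series $\cY(m_1,z_1)F(m_2,\dots,m_k)$. Here $\cY$
is of type $\binom{N}{N_1\,M_p}$ and $F$ has values in the completion of
$M_p$.
\end{itemize}
By (U2) and (B1), the bundle $\cB$ has a flat positive definite Hermitian
metric $\|\cdot\|$.

\begin{lemma}\label{jensen}
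Fix $z_2,\dots,z_k$, and let $B$ be a nonzero holomorphic section of $\cB$
over $z_1\in\C\setminus\{z_2,\dots,z_k\}$. Suppose that
$\|B\|=O(|z_1-z_j|^{\mu})$ as $z_1\to z_j$ for each $j\ge2$, and that
$\|B\|=O(|z_1|^K)$ as $z_1\to\infty$. Then $(k-1)\mu\le K$.
\end{lemma}

\begin{proof}
In a local flat orthonormal frame, $\|B\|^2$ is a sum of squares of
absolute values of holomorphic functions. Hence
\[
u(z_1)=\log\|B\|-\mu\sum_{j=2}^k\log|z_1-z_j|
\]
is subharmonic and not identically $-\infty$. It is bounded above near each
$z_j$, so it extends to a subharmonic function on $\C$. If $(k-1)\mu>K$,
then $u\to-\infty$ at infinity, contrary to the maximum principle.
\end{proof}

\subsection{Multiplicity spaces}
Let $V$ be any VOA containing $A$ as a subalgebra. Every weak $A$-module is
a direct sum of copies of the $M_i$ \cite{abd}. Thus
\[
V=\bigoplus_{i=0}^rM_i\otimes T_i,\qquad T_i=\Hom_A(M_i,V).
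\]
The eigenvalues of $L^A(0)$ will be called \emph{$A$-weights}. Put
$\delta=\min\{1,h_1,\dots,h_r\}$. By (U1), $\delta>0$ and every nonzero
$A$-weight is at least $\delta$. The kernel of $L^A(0)$ is the commutant
$\vac\otimes T_0$ of $A$. The image $L^A(0)V$ is the span of the vectors of
positive $A$-weight.

The operator $L(0)-L^A(0)$ defines a grading of each $T_i$. This grading is
bounded below and has finite dimensional pieces. We write $|t|$ for the
degree of a homogeneous $t\in T_i$, so that $\wt t(m)=\wt m+|t|$. Dually,
an $A$-module map $s\colon V\to M_i$ is \emph{homogeneous of degree} $|s|$
if it lowers weights by $|s|$. Choose homogeneous bases of the $T_i$ and
let $\mathcal{T}$ be their union. For $t\in\mathcal{T}$ let $\pi_t$ be the
corresponding projection, so that
$\sum_{t\in\mathcal T}t\pi_t=\mathrm{id}_V$ and $|\pi_t|=|t|$.

\begin{lemma}\label{intw}
Let $t\colon N_1\to V$, $t'\colon N_2\to V$ and $s\colon V\to N$ be
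homogeneous $A$-module maps, where $N_1,N_2,N$ are irreducible. Then
\[
s\,Y(tm,x)\,t'm'=x^{|s|-|t|-|t'|}\,\cY(m,x)m'
\]
for an intertwining operator $\cY$ of type $\binom{N}{N_1\,N_2}$.
\end{lemma}

\begin{proof}
Call the left side $\mathcal Z(m,x)m'$ and put $\mu=|s|-|t|-|t'|$. The
Jacobi identity for $\mathcal Z$ is inherited from $V$. Applied to $\om^A$,
it gives
\[
[L^A(0),\mathcal Z(m,x)]=\mathcal Z(L^A(0)m,x)+x\mathcal Z(L^A(-1)m,x).
\]
On the other hand, the grading of $V$ gives
\[
[L^A(0),\mathcal Z(m,x)]=\mathcal Z(L^A(0)m,x)
+\Big(x\frac{d}{dx}-\mu\Big)\mathcal Z(m,x).
\]
Hence $x^{-\mu}\mathcal Z$ has the $L^A(-1)$-derivative property.
\end{proof}

\section{Correlation functions and a nilpotent ideal of $R_V$}

In this section $V$ is an arbitrary VOA and $A$ is a unitary rational
subalgebra. We shall bound the degrees of the correlation functions whose
outgoing state annihilates $C_2(V)$.

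\subsection{Functionals of moderate growth}
For an integer $\kappa\ge0$, let $\Phi_\kappa$ be the space of all
$\varphi\in V'$ such that $\varphi(Y(u,x)v)$ contains no power $x^n$ with
$n>\kappa$, for any $u,v\in V$. Since $u_{-n}v\in C_2(V)$ for $n\ge2$, the
space $\Phi_0$ is the annihilator of $C_2(V)$. The commutator formula
\[
a_nY(u,x)v=Y(u,x)a_nv+\sum_{j\ge0}\binom nj x^{n-j}Y(a_ju,x)v
\]
shows that
\begin{equation}\label{shift}
\varphi\in\Phi_\kappa\quad\Longrightarrow\quad
\varphi\circ a_n\in\Phi_{\kappa+\max(n,0)}.
\end{equation}

For each $i$ choose a homogeneous basis of the part of $M_i'$ of weight
$\le\ell$, and let $\{e_\alpha\}$ be the union of these bases. A
homogeneous $A$-module map $s\colon V\to M_i$ is said to be
\emph{$\kappa$-moderate} if $e_\beta\circ s\in\Phi_\kappa$ for all
$e_\beta\in M_i'$.

\begin{lemma}\label{moderate}
There is a number $\kappa$, depending only on $A$, such that every
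homogeneous $\varphi\in\Phi_0$ can be written as
$\varphi=\sum_\alpha e_\alpha\circ s_\alpha$ with all $s_\alpha$
$\kappa$-moderate.
\end{lemma}

\begin{proof}
By (L1), $\varphi$ vanishes on all vectors of $A$-weight $>\ell$. Hence
$\varphi=\sum_\alpha e_\alpha\circ s_\alpha$ for some homogeneous
$A$-module maps $s_\alpha$.

Let $e_\alpha$ and $e_\beta$ belong to the same $M_i'$. The modules
$M_0',\dots,M_r'$ are irreducible and pairwise inequivalent. By the density
theorem there is a noncommutative polynomial $D_{\alpha\beta}$ in the
component operators of $A$ such that $e_\alpha\circ D_{\alpha\beta}=e_\beta$
and $e_\gamma\circ D_{\alpha\beta}=0$ for $\gamma\ne\alpha$. Then
$e_\beta\circ s_\alpha=\varphi\circ D_{\alpha\beta}$. There are finitely
many $D_{\alpha\beta}$, and they depend only on $A$. The assertion now
follows from \eqref{shift}.
\end{proof}

We fix this $\kappa$, say \emph{moderate} for $\kappa$-moderate, and put
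$K=\kappa+2\ell$.

\begin{lemma}\label{infty}
In Lemma \ref{intw}, suppose that $s$ is moderate and $\cY\neq0$. Then
$|s|-|t|-|t'|\le K$.
\end{lemma}

\begin{proof}
Take $m,m',n$ as in (L2). Then $(n\circ s)(Y(tm,x)t'm')$ is a nonzero
multiple of the power of $x$ with exponent
\[
|s|-|t|-|t'|+\wt n-\wt m-\wt m'.
\]
This exponent is at most $\kappa$, and the three weights lie in $[0,\ell]$.
\end{proof}

\subsection{The degree estimate}
Let $t_j\colon N_j\to V$, $1\le j\le k$, and $s\colon V\to N$ be
homogeneous $A$-module maps, with $N_j$ and $N$ irreducible. Put
\[
B(s;t_1,\dots,t_k)(m_1,\dots,m_k)
=s\,Y(t_1m_1,z_1)\cdots Y(t_km_k,z_k)\vac .
\]
The matrix coefficients of this expression converge to rational functions
with poles only at $z_i=z_j$. The Ward identities for $A$ hold because they
hold in $V$. Thus $B(s;t_1,\dots,t_k)$ is a single-valued holomorphic
section of $\cB$. In general it is not flat.

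\begin{proposition}\label{degree}
If $s$ is moderate and $B(s;t_1,\dots,t_k)\ne0$, then
\[
|s|-\sum_{j=1}^k|t_j|\le K_k,\qquad\text{where }\
K_k=K\Big(1+\sum_{n=1}^{k-1}\frac1n\Big).
\]
\end{proposition}

\begin{proof}
For $k=1$, apply Lemma \ref{infty} with $t'$ the inclusion of $A$ in $V$,
which has degree $0$.

Let $k\ge2$ and assume the assertion for $k-1$. Write
$B=B(s;t_1,\dots,t_k)$ and $d=|s|-\sum_j|t_j|$. Fix distinct
$z_2,\dots,z_k$ for which $B$ does not vanish identically in $z_1$. We
estimate $\|B\|$ near each $z_j$ and near infinity.

Let $2\le j\le k$. For $t\in\mathcal T$, let $\cY_t$ be the intertwining
operator that Lemma \ref{intw} attaches to $t_1$, $t_j$ and $\pi_t$. By the
commutativity and associativity of $V$, the Laurent expansion of
$B(m_1,\dots,m_k)$ at $z_1=z_j$ is
\begin{equation}\label{exp1}
\sum_{t\in\mathcal T}(z_1-z_j)^{|t|-|t_1|-|t_j|}\,
B_t\big(m_2,\dots,\cY_t(m_1,z_1-z_j)m_j,\dots,m_k\big),
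\end{equation}
where $B_t=B(s;t_2,\dots,t_{j-1},t,t_{j+1},\dots,t_k)$ is evaluated at
$z_2,\dots,z_k$. Only finitely many $t$ contribute to each power of
$z_1-z_j$.

Since $z_2,\dots,z_k$ are fixed, the second factor in each term of
\eqref{exp1} is a linear combination, with constant coefficients, of the
flat sections in (B2). Hence \eqref{exp1} expresses the coordinates of $B$
in that flat frame as formal Puiseux series in $z_1-z_j$. Their exponents
are among the numbers $|t|-|t_1|-|t_j|$ with $B_t\neq0$.

These formal series converge to the actual coordinates. Indeed, choose
finitely many matrix coefficients on which the flat frame gives a square
matrix with nonzero determinant. By Cramer's rule, both the formal and the
actual coordinates are given by the same quotients of convergent Puiseux
series.

If $B_t\ne0$, the induction hypothesis yields
\[
|t|-|t_1|-|t_j|
=d-\Big(|s|-|t|-\sum_{n\ne1,j}|t_n|\Big)\ge d-K_{k-1}.
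\]
The Gram matrix of a flat frame is constant. Therefore
\begin{equation}\label{near}
\|B\|=O\big(|z_1-z_j|^{\,d-K_{k-1}}\big)\qquad(z_1\to z_j).
\end{equation}

Next, let $\cY^t$ be the intertwining operator attached to $t_1$, $t$ and
$s$. The Laurent expansion of $B(m_1,\dots,m_k)$ at $z_1=\infty$ is
\[
\sum_{t\in\mathcal T}z_1^{|s|-|t_1|-|t|}\,
\cY^t(m_1,z_1)\,B(\pi_t;t_2,\dots,t_k)(m_2,\dots,m_k).
\]
As before, the coordinates of $B$ in the flat frame (B3) are convergent
Puiseux series in $z_1^{-1}$. The exponents of $z_1$ which occur are among
the numbers $|s|-|t_1|-|t|$ with $\cY^t\ne0$. By Lemma \ref{infty} these
are at most $K$. Hence
\begin{equation}\label{far}
\|B\|=O(|z_1|^K)\qquad(z_1\to\infty).
\end{equation}

By \eqref{near}, \eqref{far} and Lemma \ref{jensen}, we have
$(k-1)(d-K_{k-1})\le K$. This says that $d\le K_k$.
\end{proof}

\begin{theorem}\label{nil}
Let $A$ be a unitary rational VOA. There is an integer $k_0=k_0(A)$ with
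the following property. For every VOA $V$ containing $A$ as a subalgebra,
and all $v^1,\dots,v^{k_0}\in L^A(0)V$,
\[
v^1_{-1}v^2_{-1}\cdots v^{k_0}_{-1}\vac\in C_2(V).
\]
In other words, the image of $L^A(0)V$ generates a nilpotent ideal of
$R_V$.
\end{theorem}

\begin{proof}
Since $K_k=O(\log k)$, we can choose $k=k_0$ with $k\delta-\ell>K_k$. By
linearity we may assume that $v^j=t_j(m_j)$, where $t_j$ and $m_j$ are
homogeneous and $\wt m_j\ge\delta$.

Suppose that $v=v^1_{-1}\cdots v^k_{-1}\vac$ is not in $C_2(V)$. Then
$\varphi(v)\neq0$ for some homogeneous $\varphi\in\Phi_0$. By Lemma
\ref{moderate}, we have $(e_\alpha\circ s)(v)\ne0$ for some $\alpha$ and
some moderate $s$. The vector $v$ is the constant term of
$Y(v^1,z_1)\cdots Y(v^k,z_k)\vac$, so $B(s;t_1,\dots,t_k)\ne0$. Comparing
weights, we obtain
\[
|s|-\sum_{j=1}^k|t_j|=\sum_{j=1}^k\wt m_j-\wt e_\alpha
\ge k\delta-\ell>K_k .
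\]
This contradicts Proposition \ref{degree}.
\end{proof}

\subsection{Generation by unitary rational subalgebras}

\begin{lemma}\label{vaclike}
Suppose that $V$ is generated, as a vertex algebra, by a family
$\mathcal A$ of unitary rational subalgebras. Let $X$ be a weak $V$-module,
and let $x\in X$ satisfy $L^A(0)x=0$ for all $A\in\mathcal A$. Then
$L(0)x=0$, and $v\mapsto v_{-1}x$ is a $V$-module map $V\to X$.
\end{lemma}

\begin{proof}
By (U1), $x$ lies in $\vac\otimes\Hom_A(A,X)$. Hence $a_nx=0$ for all
$a\in A$ and $n\ge0$. The set of all $v\in V$ with $v_nx=0$ for $n\geq0$ is
a vertex subalgebra, so it is equal to $V$. In particular
$L(-1)x=L(0)x=0$. Thus $x$ is a vacuum-like vector, and the last assertion
is \cite[Proposition 3.4]{li1}.
\end{proof}

\begin{corollary}\label{point}
Let $V$ be a VOA generated by a family $\mathcal A$ of unitary rational
subalgebras. Then the ideal $\mathfrak m$ of $R_V$ spanned by the elements
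of positive weight is nil, so the associated variety of $V$ is a point. If
$\mathcal A$ is finite, then $\mathfrak m^n=0$ for
$n=\sum_{A\in\mathcal A}k_0(A)$. If $V$ is strongly finitely generated,
then $V$ is $C_2$-cofinite.
\end{corollary}

\begin{proof}
The subspaces $L^A(0)V$ are graded. Let $\varphi\in V'$ be homogeneous and
vanish on all of them. Since $L(1)\om^A=0$, the operator $L^A(0)$ on $V'$
is the transpose of $L^A(0)$ on $V$. Thus $L^A(0)\varphi=0$ for all $A$,
and $\varphi$ has weight $0$ by Lemma \ref{vaclike}. Therefore
\[
\bigoplus_{n>0}V_n=\sum_{A\in\mathcal A}L^A(0)V .
\]
By Theorem \ref{nil}, $\mathfrak m$ is then a sum of nilpotent ideals, of
indices at most $k_0(A)$. This proves the first two assertions. The last
one follows because a commutative algebra generated by finitely many
nilpotent elements is finite dimensional.
\end{proof}

\section{Conformal weights and rationality}

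In this section $V$ is a $C_2$-cofinite VOA of central charge $c$, and
$\cC$ is the category of its finitely generated weak modules. We recall the
following facts from Huang \cite{h2} and Miyamoto \cite{m2}.

The category $\cC$ is a finite abelian category; in particular every
irreducible module $M$ has a projective cover $P_M$. It is a braided
monoidal category with unit $V$ and right exact tensor product $\boxtimes$.
Each $X\in\cC$ is a direct sum of finite dimensional generalized
eigenspaces $X_{[n]}$ of $L(0)$. The weights $n$ and the central charge are
rational. Let $h$ be the smallest weight occurring in any module. Clearly
$h\le0$.

Put $q=e^{2\pi\sqrt{-1}\tau}$ and $Z_M(v,\tau)=\Tr_Mo(v)q^{L(0)-c/24}$,
where $o(v)$ is the weight preserving component operator of $v$. Let $v$
have weight $n$ in Zhu's second grading \cite{zhu}, and set
\[
\widehat Z_M(v,\tau)=\tau^{-n}Z_M(v,-1/\tau).
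\]
By Miyamoto's theorem \cite[Theorem 5.5]{m2}, in the formulation of
\cite{an,h3}, the function $\widehat Z_M$ is a finite sum of
\emph{pseudo-trace functions}
\begin{equation}\label{pseudo}
(v,\tau)\longmapsto\Tr^\sigma_X\,f\,o(v)\,q^{L(0)-c/24}.
\end{equation}
Here $X\in\cC$, and $P$ is a finite dimensional algebra acting on $X$ by
$V$-endomorphisms in such a way that $X$ is $P$-projective. Moreover,
$f\in\End_V(X)$ commutes with $P$, $\sigma$ is a symmetric linear function
on $P$, and $\Tr^\sigma$ is the Hattori--Stallings trace followed by
$\sigma$.

Let $A$ be a unitary rational subalgebra of $V$, with trace functions
$Z_i(a,\tau)$ on its modules $M_i$. For $X\in\cC$, let $X_{i,b}$ be the
generalized $b$-eigenspace of $L(0)-L^A(0)$ on $\Hom_A(M_i,X)$. For an
irreducible $V$-module $M$ put
\[
T_i^M(\tau)=\sum_b(\dim M_{i,b})\,q^{\,b-(c-c_A)/24}.
\]
Then
\begin{equation}\label{branch}
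Z_M(a,\tau)=\sum_{i=0}^rZ_i(a,\tau)\,T_i^M(\tau)\qquad(a\in A).
\end{equation}

\begin{lemma}\label{restrict}
There are polynomials $p_{MW}$, indexed by pairs of irreducible
$V$-modules, such that
\[
\widehat Z_M(a,\tau)=\sum_Wp_{MW}(\tau)Z_W(a,\tau)
\qquad\text{for all }a\in A.
\]
\end{lemma}

\begin{proof}
It suffices to treat one function \eqref{pseudo}. The nilpotent part $\nu$
of $L(0)$ on $X$ is a $V$-endomorphism commuting with $P$. Put
$g(\tau)=fe^{2\pi\sqrt{-1}\tau\nu}$; this is a polynomial in $\tau$. For
$v=a\in A$, the value of \eqref{pseudo} is
\[
\sum_iZ_i(a,\tau)\sum_bq^{\,b-(c-c_A)/24}\,\Tr^\sigma_{X_{i,b}}g(\tau).
\]
The functor $X\mapsto X_{i,b}$ is exact. Since $\cC$ is finite, it is
represented by a projective object. Evaluating it on the irreducible
modules, we find an isomorphism
\[
X_{i,b}\cong\bigoplus_W\Hom_V(P_W,X)^{\oplus\dim W_{i,b}}
\]
which is natural in $X$, and hence compatible with $P$ and $g(\tau)$. In
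particular each $\Hom_V(P_W,X)$ is $P$-projective, and
\[
\Tr^\sigma_{X_{i,b}}g(\tau)
=\sum_W(\dim W_{i,b})\,\Tr^\sigma_{\Hom_V(P_W,X)}g(\tau).
\]
The last traces are polynomials in $\tau$ which do not depend on $i$ or
$b$. Now use \eqref{branch}.
\end{proof}

\begin{proposition}\label{lower}
On every module in $\cC$, all eigenvalues of $L(0)-L^A(0)$ are at least
$h$.
\end{proposition}

\begin{proof}
It is enough to consider an irreducible module $M$. On $A$, Zhu's second
gradings for $A$ and for $V$ agree. By \eqref{branch}, Lemma \ref{restrict}
and the modular invariance of the $Z_i$, the expression
\[
\sum_jZ_j(a,\tau)\Big(\sum_iS_{ij}T_i^M(-1/\tau)
-\sum_Wp_{MW}(\tau)T_j^W(\tau)\Big)
\]
vanishes for all $a\in A$. Since Zhu's algebra of $A$ is semisimple, there
are $a^0,\dots,a^r\in A$ such that $o(a^i)$ acts as $\delta_{ij}$ on the
top level of $M_j$. Then $\det(Z_j(a^i,\tau))$ is not identically zero, and
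so
\begin{equation}\label{Tmod}
\sum_iS_{ij}T_i^M(-1/\tau)=\sum_Wp_{MW}(\tau)T_j^W(\tau)
\qquad\text{for all }j.
\end{equation}

Let $\tau=\sqrt{-1}/y$ with $y\to+\infty$. Lemma \ref{restrict} with
$a=\vac$ gives
\[
Z_W(\vac,\tau)=\widehat Z_W(\vac,\sqrt{-1}\,y)
=O\big(y^De^{2\pi y(c/24-h)}\big)
\]
for some $D$. By (U1), we have
$Z_j(\vac,\tau)\sim S_{j0}\,e^{2\pi yc_A/24}$ with $S_{j0}>0$. For $a=\vac$
all terms of \eqref{branch} are nonnegative on the imaginary axis. Hence
\[
0\le T_j^W(\tau)\le\frac{Z_W(\vac,\tau)}{Z_j(\vac,\tau)}
=O\big(y^De^{2\pi y((c-c_A)/24-h)}\big).
\]
The matrix $(S_{ij})$ is invertible and the $p_{MW}(\tau)$ remain bounded.
By \eqref{Tmod}, the same upper bound therefore holds for
$T_i^M(\sqrt{-1}\,y)$. If $M_{i,b}\neq0$, then
$T_i^M(\sqrt{-1}\,y)\ge e^{2\pi y((c-c_A)/24-b)}$. Thus $b\ge h$.
\end{proof}

\begin{theorem}\label{main}
Let $V$ be a simple VOA generated by unitary rational subalgebras. Then the
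following are equivalent.
\begin{enumerate}
\item $V$ is strongly finitely generated.
\item $V$ is $C_2$-cofinite.
\item $V$ is strongly rational.
\end{enumerate}
If these conditions hold, every irreducible $V$-module not isomorphic to
$V$ has positive lowest weight.
\end{theorem}

\begin{proof}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear, and
$(1)\Rightarrow(2)$ is contained in Corollary \ref{point}.

Assume (2). Let $X\in\cC$ and let $A$ be one of the generating subalgebras.
On $X_{[h]}$ the operator $L^A(0)$ is diagonalizable with nonnegative
eigenvalues. By Proposition \ref{lower} none of them is positive, so
$L^A(0)X_{[h]}=0$. This holds for every $A$. Hence Lemma \ref{vaclike}
shows that $h=0$ and that evaluation at $\vac$ is an isomorphism
\begin{equation}\label{proj}
\Hom_V(V,X)\cong X_{[0]} .
\end{equation}
Consequently $V$ is the only irreducible module with a vector of weight
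$\le0$. In particular $V'\cong V$. The right side of \eqref{proj} is an
exact functor of $X$, so $V$ is projective in $\cC$.

Let $M$ be an irreducible module. Since $V\cong V'$ is simple, the
canonical intertwining operator gives a surjection $M'\boxtimes M\to V$.
This surjection splits because $V$ is projective.

The functor $\boxtimes$ is right exact and there are finitely many
irreducible modules. Hence the length of $M^{\boxtimes n}$ grows at most
exponentially in $n$, and $\dim\End_V(M^{\boxtimes n})<n!$ for large $n$.

Etingof and Penneys \cite[Theorem 1.1]{ep} prove the following, for a
Cauchy complete braided category with finite dimensional morphism spaces
whose unit has only scalar endomorphisms. An indecomposable object $M$ is
rigid if the unit is a direct summand of some $Y\boxtimes M$ and
$\dim\End(M^{\boxtimes n})<n!$ for some $n$. So our $M$ has a dual $M^*$,
and
\[
\Hom_V(M,X)\cong\Hom_V(V,X\boxtimes M^*).
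\]
The right side takes surjections to surjections, so $M$ is projective. Thus
$\cC$ is semisimple. Every weak module is a sum of objects of $\cC$, and
hence $V$ is rational.
\end{proof}

\section{Virasoro vectors and the unitary series}

We now specialize to Virasoro subalgebras. An Ising vector $e$ always
satisfies the condition $L(1)e=0$ in our definition of a subalgebra.
Indeed, put $J=L(1)e\in V_1$. Applying $L(1)$ to $e_1e=2e$ gives
$e_1J+J_1e=2J$, and skew-symmetry gives $J_1e=e_1J$. Thus $e_1J=J$. No
$L(1/2,0)$-module has a vector of weight $1$, so $J=0$. Corollary
\ref{point} and Theorem \ref{main} therefore have the following
consequence.

\begin{corollary}
Let $V$ be a VOA generated by any set of Ising vectors. Then the associated
variety of $V$ is a point. If $V$ is simple and strongly finitely
generated, then $V$ is strongly rational, and its irreducible modules other
than $V$ have positive lowest weights.
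\end{corollary}

For coprime integers $2\le p<p'$, put $c_{p,p'}=1-6(p-p')^2/pp'$. The VOAs
$L(c_{p,p'},0)$ are all strongly rational, and they are unitary exactly
when $p'=p+1$. The next theorem characterizes the unitary ones without
reference to a Hermitian form.

\begin{theorem}\label{series}
Let $c=c_{p,p'}\neq0$. The following are equivalent.
\begin{enumerate}
\item $p'=p+1$.
\item Every simple, strongly finitely generated VOA which is generated by
subalgebras isomorphic to $L(c,0)$ is strongly rational.
\item Every such VOA is $C_2$-cofinite.
\end{enumerate}
If $p'\ge p+2$, there is a self-contragredient counterexample to $(3)$
which is generated by ten copies of $L(c,0)$.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, only the last assertion needs a proof. Let
$u=p'-p\ge2$ and $k=-2+p/u$. This is a nonintegral admissible level for
$\mathfrak{sl}_2$. Consider the tensor product of simple affine VOAs
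\[
V=L_k(\mathfrak{sl}_2)\otimes L_1(\mathfrak{sl}_2).
\]
It is simple, self-contragredient and strongly generated by $V_1$. It is
not $C_2$-cofinite, since $k$ is not a nonnegative integer \cite{dm2}.

Let $\om'$ and $\om''$ be the Virasoro elements of the two factors. Let
$J^a$ and $K^a$, $1\le a\le3$, be the currents of the two factors which
correspond to an orthonormal basis of $\mathfrak{sl}_2$. The Virasoro
element of the commutant of the diagonal affine subalgebra is
\[
e=\frac1{k+3}\Big(\om'+k\om''-\sum_aJ^a\otimes K^a\Big).
\]
Its central charge is $1-6/((k+2)(k+3))=c$, and it generates the simple
Virasoro VOA $L(c,0)$ (\cite{kw}, \cite[Main Theorem 1]{acl}).

The group $\mathrm{SO}_3(\C)$ acts on $V$ through the second factor. The
conjugates of $e$ under this action are
\[
e_g=\frac1{k+3}\Big(\om'+k\om''-\sum_{a,b}g_{ba}\,J^a\otimes K^b\Big),
\qquad g\in\mathrm{SO}_3(\C).
\]
The constant function and the nine matrix entries are linearly independent
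functions on $\mathrm{SO}_3(\C)$. Hence the $e_g$ span a space of dimension
ten, which contains every $J^a\otimes K^b$. Choose ten of the $e_g$ which
form a basis of this space, and let $U$ be the vertex subalgebra they
generate. The affine commutation relations give
\[
(J^a\otimes K^b)_2(J^{a'}\otimes K^{b'})
=k\,\delta_{aa'}\,\vac\otimes[K^b,K^{b'}]
+\delta_{bb'}\,[J^a,J^{a'}]\otimes\vac .
\]
Since $k\ne0$, it follows that $U\supset V_1$. Hence $U=V$.
\end{proof}

\begin{remark}
In the examples of Theorem \ref{series} the generating subalgebras are
strongly rational, but they have modules of negative weight, so (U1) fails.
The smallest case is
$L_{-4/3}(\mathfrak{sl}_2)\otimes L_1(\mathfrak{sl}_2)$, which is generated
by copies of the Lee--Yang model $L(-22/5,0)$.
\end{remark}

\end{document}
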